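\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[framemethod=tikz]{mdframed}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{observation}[lemma]{Observation}

\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\rev}[1]{\overline{#1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Match}{\mathsf{Match}}
\newcommand{\Bundle}{\mathsf{Bundle}}
\newcommand{\Sparsify}{\mathsf{Sparsify}}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}}
\newenvironment{shaded}{\begin{mdframed}[backgroundcolor=gray!20]}{\end{mdframed}}

\begin{document}

\title{Deterministic Distributed Construction of Sparse Spanners\\ in a Constant Number of Rounds}
\author{Claude}
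\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A spanner with constant stretch and $n^{1+\varepsilon}$ edges can be built in a constant number of distributed rounds, if the algorithm may use either random bits or large messages. Without both, the known algorithms take at least logarithmic time. The exception is the two-round $3$-spanner of Grossman and Parter, which has $O(n^{3/2})$ edges and needs small IDs.

We show that neither randomness nor large messages are needed. For every $k$ and all sufficiently large $n$, a deterministic \congest\ algorithm computes a spanner with at most $n^{1+1/k}$ edges and stretch $2^{O(k^2)}$ in $2^{O(k^2)}$ rounds. It handles weighted graphs and arbitrary $O(\log n)$-bit IDs, and its local computation is polynomial. The spanner is read off a stronger object: a multigraph on $n^{1+1/k}$ vertex pairs that embeds into the network, and into which the network embeds, with constant dilation and constant congestion. This also gives constant-round deterministic constructions of spectral sparsifiers, fault-tolerant spanners and connectivity certificates.
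\end{abstract}

\tableofcontents

\section{Introduction \& Related Work}

A $t$-spanner of a graph is a subgraph that preserves all distances up to a factor of $t$, called the stretch. Spanners serve as sparse backbones for routing, synchronization and distance computation. Every $n$-vertex graph has a $(2k-1)$-spanner with $O(n^{1+1/k})$ edges \cite{ADDJS}. We study their construction in the \congest\ model, where an edge carries $O(\log n)$ bits per round.

Finding such a spanner is a local task, in the strong sense that the running time need not depend on $n$. This is known in two ways. With random bits, the algorithms of Baswana and Sen \cite{BS} and of Elkin and Neiman \cite{EN} take a number of \congest\ rounds that depends only on $k$. With unbounded messages, the deterministic algorithm of Derbel, Gavoille, Peleg and Viennot \cite{DGPV08} takes $k$ rounds. The problem of giving up both resources was raised in \cite{DGPV09,Pettie}, and is the subject of the work of Grossman and Parter \cite{GP}. We ask whether constant time survives:
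\begin{center}
\emph{Can a deterministic \congest\ algorithm find a constant-stretch spanner\\ with $n^{1+\varepsilon}$ edges in $O(1)$ rounds?}
\end{center}

\paragraph{State of the art for deterministic algorithms with small messages:}
For stretch $2k-1$, Derbel, Mosbah and Zemmari \cite{DMZ} needed $O(n^{1-1/k})$ rounds. Grossman and Parter \cite{GP} brought this down to $O(2^k n^{1/2-1/k})$ for even $k$. Ghaffari and Kuhn \cite{GK} derandomized the Baswana--Sen algorithm by means of a network decomposition, which takes polylogarithmic time after \cite{RG}. Later work \cite{BEGGHIR,GGHIR} matched the size bounds of Baswana and Sen, again in polylogarithmic time.

Allowing a larger stretch has not led to faster algorithms. For example, Barenboim, Elkin and Gavoille \cite{BEG} obtain stretch $O(\log^{k-1}n)$ with $O(n^{1+1/k})$ edges in $O(\log^{k-1}n)$ rounds. The one constant-time result we know of is in \cite{GP}: a $3$-spanner with $O(n^{3/2})$ edges takes two rounds if the IDs are at most $O(n)$, and $O(\log n)$ rounds otherwise. To our knowledge, no $o(\log n)$-round algorithm was known for $n^{3/2-\varepsilon}$ edges and any constant stretch.

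\paragraph{State of the art in other settings:}
In the congested clique and in linear-memory MPC, Cho, Dory, Maus and de Vos \cite{CDMV} compute $O(k)$-spanners with $O(n^{1+1/k})$ edges deterministically in $O(1)$ rounds. There all machines can agree on a seed at once, which is impossible in a network of large diameter. Fault-tolerant spanners and connectivity certificates have fast randomized \congest\ algorithms \cite{Parter19,DR,Parter22,BEGGHIR}. Outside the distributed setting, flow emulators \cite{HHLRS} and router decompositions \cite{CP} give sparse structures with short embedding paths, at the price of a small polynomial congestion.

\paragraph{A note on derandomization:}
The polylogarithmic algorithms above all select a sparse set of cluster centers that lies close to most vertices of high degree. Sampling finds such a set without communication, but no deterministic constant-time method is known, even with unbounded messages. Our algorithm never selects centers and forms no clusters.

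\subsection{Our Contribution}

We answer the question affirmatively. Throughout, IDs and edge weights are integers bounded by $n^c$ for a fixed constant $c\ge1$, and $C$ is a sufficiently large constant that depends only on $c$.

\begin{shaded}
\begin{theorem}[Spanners]\label{thm:spanner}
For every $k\ge 1$ and $n\ge 2^{Ck^3}$, there is a deterministic \congest\ algorithm that, given a weighted $n$-vertex graph, computes a $2^{O(k^2)}$-spanner with at most $n^{1+1/k}$ edges in $2^{O(k^2)}$ rounds. Its local computation is polynomial in $n$.
\end{theorem}
\end{shaded}

For fixed $k$ the condition on $n$ is harmless, since a smaller graph has only $O(n)$ edges. Theorem \ref{thm:spanner} is derived from a sparsifier that preserves bandwidth as well as distances. An \emph{embedding} of one multigraph into another, on the same vertices, maps each edge to a walk between its endpoints. Its \emph{dilation} is the length of the longest walk, and its \emph{congestion} is the largest number of times that an edge is traversed.

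\begin{shaded}
\begin{theorem}[Two-Way Sparsifiers]\label{thm:sparsifier}
For every $k\ge1$ and $n\ge 2^{Ck^3}$, there is a deterministic \congest\ algorithm that, given an unweighted $n$-vertex graph $G$, computes in $2^{O(k^2)}$ rounds a multigraph $F$ on the same vertices such that:
\begin{enumerate}
\item the edges of $F$ join at most $n^{1+1/k}$ distinct pairs of vertices;
\item $G$ embeds into $F$ with dilation $O(k)$ and congestion $1$;
\item $F$ embeds into $G$ with dilation and congestion $2^{O(k^2)}$.
\end{enumerate}
\end{theorem}
\end{shaded}

Viewed as a weighted graph with at most $n^{1+1/k}$ edges, $F$ approximates the cuts, the multicommodity flows and the Laplacian of $G$ within a factor of $2^{O(k^2)}$. It need not be a subgraph of $G$.

The constant congestion also gives fault tolerance, in time independent of the number of faults. A subgraph $H$ is an \emph{$f$-fault-tolerant $t$-spanner} of $G$ if $H\setminus E_0$ is a $t$-spanner of $G\setminus E_0$ for every set $E_0$ of at most $f$ edges. Such an $H$ is in particular a certificate for $(f+1)$-edge-connectivity \cite{Parter19}.

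\begin{shaded}
\begin{theorem}[Fault-Tolerant Spanners]\label{thm:ft}
In the setting of Theorem \ref{thm:spanner}, and for every integer $f\ge0$, an $f$-fault-tolerant $2^{O(k^2)}$-spanner with at most $(f+1)n^{1+1/k}$ edges can be computed deterministically in $2^{O(k^2)}$ rounds.
\end{theorem}
\end{shaded}

We do not reach the optimal stretch. For stretch $2k-1$, the polylogarithmic algorithms remain the fastest, and it is open whether stretch $2k-1$, or even $\mathrm{poly}(k)$, is possible in time independent of $n$.

\subsection{Our Approach and Key Ideas in a Nutshell}

In this overview $k$ is a constant. Write each ID as $L=O(k)$ digits in base $b=n^{\Theta(1/k)}$.

\paragraph{A solution with large messages:}
The two-round algorithm of \cite{GP} splits an ID into two halves. A natural extension treats the digits one at a time. For each value $a$, a vertex $x$ keeps one edge, to a neighbor $x_a$ whose first digit is $a$. Any other edge $(x,y)$, where $y$ has first digit $a$, is replaced by a virtual edge $(x_a,y)$. The ends of a virtual edge agree on their first digit, so we may recurse on the second digit. After $L$ levels the two ends coincide.

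The obstacle is congestion. All the virtual edges that $x$ creates for the value $a$ pass through the single edge $(x,x_a)$. Spreading them over a binary tree removes the congestion, but multiplies the stretch by $\log n$ at every level.

\subsubsection{Key Idea (I): Bundling Walks}
We give up the requirement that $x_a$ be a neighbor of $x$. Instead, we \emph{prolong} each edge $(x,y)$ beyond $y$ to a walk of constant length, which ends at a vertex $x'$ with the same first digit as $y$. The walks have constant congestion, yet altogether they join only $n\cdot b^{O(1)}$ distinct pairs $(x,x')$. The spanner pays for one walk per pair. Each edge still has its own walk for communication, and the part of that walk between $y$ and $x'$ is the virtual edge for the next level.

\subsubsection{Key Idea (II): Forcing Walks to Collide by Local Matchings}
To make the walks share endpoints, we confine both ends of each walk to smaller and smaller sets of IDs. We fix a family of small sets, such that any two large sets of IDs both meet some member of the family. A vertex $v$ now matches walks that arrive at it with walks that leave it, so that the two far ends lie in a common member. A \emph{maximal} matching suffices: the unmatched walks on one of the two sides have few distinct far ends. All members of the family are used at once, so there is no seed to agree on.

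This fails if the walks that arrive at $v$ come from a few sources. A preliminary matching of the same kind prevents that. The vertex $v$ hands out \emph{tickets} to its edges, and each source is accepted by only a small fraction of the tickets.

\paragraph{Sources of the ideas.}
Correcting one digit at a time is familiar from prefix routing \cite{PRR}, and hierarchies of embedded virtual graphs are used for routing in \cite{GKS}. Merging objects so that they agree on successive digits is the principle of the algorithms of Blum, Kalai and Wasserman \cite{BKW} and Wagner \cite{Wagner}. Replacing all pairs of edges at a vertex by a sparse pattern appears in derandomized squaring \cite{RV}. Our set family follows the way Wigderson and Zuckerman \cite{WZ} build expanding graphs from extractors. To our knowledge, the bundling procedure is new.

\paragraph{Roadmap.}
Section \ref{sec:warm} gives the simple algorithm with polylogarithmic stretch. Section \ref{sec:main} treats constant stretch. We construct the set family and the tickets in Section \ref{sec:families}, and bundle walks in Section \ref{sec:bundle}. The algorithm is in Section \ref{sec:alg} and its analysis in Section \ref{sec:analysis}.

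\section{Preliminaries, Notation and Model}

\paragraph{Notation.}
The input $G=(V,E)$ is a simple undirected graph with $n$ vertices and $m\le n^2/2$ edges. Logarithms are to base $2$, and $[N]=\{0,\dots,N-1\}$. To show that $H$ is a $t$-spanner, it suffices to check that $\dist(x,y,H)\le t\cdot w(x,y)$ for each edge $(x,y)$, where $w$ is the weight. Graphs are unweighted until Section \ref{sec:analysis}.

\paragraph{The Communication Model.}
In each synchronous round, a vertex may send $O(\log n)$ bits over each of its edges. The vertices have distinct IDs in $[n^c]$, and we identify a vertex with its ID. They know $n$, $c$ and the parameters of the problem. In the end, each vertex knows which of its edges belong to the output. Hidden constants may depend on $c$ but not on $k$.

\paragraph{Links.}
A \emph{link} is a directed walk in $G$, which leads from its \emph{tail} to its \emph{head}. The two may coincide. We write $\rev{P}$ for the reversal of $P$, and $PQ$ for concatenation. Dilation and congestion of a family of links are defined as for embeddings, counting traversals with multiplicity and in both directions.

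A family is \emph{installed} if each link has an $O(\log n)$-bit name, and each vertex knows, for each of its occurrences on a link, the name, the position and the adjacent edges of the link.

\begin{observation}\label{obs:sim}
Let $\cP$ be an installed family with dilation at most $\lambda$ and congestion at most $\gamma$. In $O(\lambda\gamma)$ rounds, one can send an $O(\log n)$-bit message along every link, in either direction. In the same time one can install new links, each made of at most three segments of links of $\cP$, possibly reversed. This assumes that each link of $\cP$ is used $O(1)$ times, and that the vertices at the ends of the segments know which segments to join.
\end{observation}
\begin{proof}
Use $\lambda$ phases of $\gamma$ rounds each. In every phase each message advances by one edge, and at most $\gamma$ messages need any given edge. A new link is installed by sweeping it $O(1)$ times with a message that carries its name and a position counter.
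\end{proof}

\section{Polylogarithmic Stretch in $O(1)$ Rounds}\label{sec:warm}

We start with the binary-tree version of the digit-by-digit algorithm. It is not used later, but it shows how links are handled.

\begin{lemma}\label{lem:warm}
If the IDs consist of $L$ digits in base $b$, then a spanner with at most $2^Lbn$ edges and stretch at most $2(4\log n)^{L-1}$ can be computed deterministically in $O(6^L)$ rounds.
\end{lemma}
\begin{proof}
We maintain a family of level-$j$ links, each of whose two ends agree on their first $j$ digits. The level-$0$ links are the edges, oriented from the smaller ID to the larger. For $j=0,\dots,L-1$, each vertex groups the level-$j$ links of which it is the tail by digit $j+1$ of their heads. For each group $P_1,\dots,P_s$, it adds the edges of $P_1$ to $H$. It then creates the level-$(j+1)$ links $\rev{P_{\lfloor i/2\rfloor}}P_i$ for $2\le i\le s$.

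Each link is used in at most three new links. Hence level $j$ has dilation $2^j$ and congestion at most $3^j$, and Observation \ref{obs:sim} gives the running time. Level $j$ adds at most $2^jbn$ edges, which gives the size.

Let $\sigma_j$ be the largest distance in $H$ between the ends of a level-$j$ link, so that $\sigma_L=0$. The number of links never grows, so $s\le n^2$. The head of $P_i$ is therefore joined to the head of $P_1$ by at most $2\log n$ links of level $j+1$. Thus $\sigma_j\le 2^j+2\sigma_{j+1}\log n$, and $\sigma_0\le\sum_{j<L}(4\log n)^j\le 2(4\log n)^{L-1}$.
\end{proof}

For IDs in $[n]$ and constant $k$, take $b=\lceil n^{1/k}\rceil$ and $L=k$. This already gives the size and stretch of \cite{BEG} in constant time.

\section{Constant Stretch in $O(1)$ Rounds}\label{sec:main}

\paragraph{Parameters.}
Let $b$ be the largest power of two that is at most $n^{1/(20k)}$, and put
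\[
L=\lceil c\log_b n\rceil,\qquad U=b^L,\qquad D=b^{15},\qquad \Phi=8L\cdot 3^{L^2},\qquad r=\log U+\log D .
\]
Each ID lies in $[U]$ and is read as $L$ digits in base $b$. Since $n\ge 2^{Ck^3}$, we have $\log b\ge(\log n)/(40k)$. Hence $L=O(k)$, $\Phi=2^{O(k^2)}$, $U\le bn^c$ and $r=O(\log n)$.

Fact \ref{fact:ext} below supplies one more parameter, $T=(\log n)^{O(1)}$. We will use
\begin{equation}\label{eq:par}
16L^4\,T^L\log n\le b\qquad\text{and}\qquad \Phi\le b .
\end{equation}
Both left-hand sides have logarithm $O(k^2+k\log\log n)$. As $k\le(C^{-1}\log n)^{1/3}$, this is at most $(\log n)/(40k)$ when $C$ is large enough. In particular, $10T\le b$.

\subsection{Key Tool (I): Splitting Families and Tickets}\label{sec:families}

The two objects of this subsection do not depend on $G$, and each vertex computes them by itself. Both come from the extractors of Guruswami, Umans and Vadhan \cite[Theorem 1.5]{GUV}. We state their result for error $1/10$ and output length equal to half the min-entropy, with the seeds padded to a common length.

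\begin{fact}[\cite{GUV}]\label{fact:ext}
For every $r\ge2$ there is $T=r^{O(1)}$ with the following property. For every power of two $M\ge2$ with $M^2\le 2^r$, there is a function $\Ext:\{0,1\}^r\times[T]\to[M]$, computable in time polynomial in $r$, such that for all $X\subseteq\{0,1\}^r$ with $|X|\ge M^2$ and all $Z\subseteq[M]$,
\[
\Bigl|\Pr_{x\in X,\ t\in[T]}\bigl[\Ext(x,t)\in Z\bigr]-|Z|/M\Bigr|\le 1/10 .
\]
\end{fact}

We call the values $\Ext(x,t)$, $t\in[T]$, the \emph{labels} of $x$. By Fact \ref{fact:ext}, any $M^2$ strings together have at least $0.9M$ distinct labels. A label is \emph{crowded} for a nonempty set $W$ if more than $10T|W|/M$ pairs in $W\times[T]$ are mapped to it. By counting, at most $0.1M$ labels are crowded for $W$. IDs are padded to $r$ bits.

\begin{lemma}[Splitting Family]\label{lem:split}
For every nonempty $S\subseteq[U]$ there are sets $S_\ell\subseteq S$, indexed by $\ell\in[b^2]$ and computable from $S$ in time polynomial in $n$, such that:
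\begin{description}
\item[(F1)] $|S_\ell|\le|S|/b$ for every $\ell$;
\item[(F2)] every ID belongs to at most $T$ of the sets;
\item[(F3)] if $X,Y\subseteq S$ and $|X|,|Y|\ge b^4$, then some $S_\ell$ meets both $X$ and $Y$.
\end{description}
\end{lemma}
\begin{proof}
Take $M=b^2$. If $\ell$ is crowded for $S$, let $S_\ell$ be empty. Otherwise let $S_\ell$ consist of the elements of $S$ that have $\ell$ as a label. Then $|S_\ell|\le10T|S|/b^2\le|S|/b$, and (F2) is immediate. For (F3), the sets $X$ and $Y$ have at least $0.8M$ labels in common, and at most $0.1M$ of these are crowded.
\end{proof}

A \emph{ticket} of a vertex $v$ is a pair $(v,j)$ with $j\in[D]$, written as an $r$-bit string.

\begin{lemma}[Tickets]\label{lem:tickets}
One can define, and decide in time polynomial in $n$, when a ticket is \emph{valid} and when a ticket \emph{accepts} an ID, such that:
\begin{description}
\item[(T1)] every vertex has fewer than $b^{14}$ invalid tickets;
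\item[(T2)] for all $v$ and $x$, at most $D/b^5$ tickets of $v$ accept $x$;
\item[(T3)] among any $b^{14}$ distinct valid tickets, possibly of different vertices, and any $b^{14}$ distinct IDs, some ticket accepts some ID.
\end{description}
\end{lemma}
\begin{proof}
Take $M=b^7$, and let $W_v$ be the set of tickets of $v$. For $\tau\in W_v$, call a seed $t$ \emph{good} if $\Ext(\tau,t)$ is not crowded for $W_v$. The ticket $\tau$ is valid if at least $3T/4$ seeds are good for it. It accepts $x$ if $\Ext(\tau,t)$ is a label of $x$ for some good seed $t$.

Suppose that $v$ has at least $M^2=b^{14}$ invalid tickets. A random one of them, with a random seed, gives a label crowded for $W_v$ with probability more than $1/4$. Fact \ref{fact:ext} bounds this probability by $0.1+0.1$. This proves (T1).

An ID $x$ has at most $T$ labels. A label that is not crowded for $W_v$ belongs to at most $10TD/b^7$ tickets of $v$. So at most $10T^2D/b^7\le D/b^5$ tickets of $v$ accept $x$, which is (T2).

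For (T3), let $Z$ be the set of labels that the given tickets obtain from their good seeds. A random one of these tickets, with a random seed, gives a label in $Z$ with probability at least $3/4$. Hence $|Z|\ge0.65M$. The given IDs have at least $0.9M$ labels, so one of these labels lies in $Z$.
\end{proof}

\subsection{Key Tool (II): Bundling Walks}\label{sec:bundle}

We first describe a single step on a directed graph $J$ that has no parallel arcs, though it may have loops. We write $|J|$ for its number of arcs. All vertices of $J$ lie in a set $S\subseteq[U]$ that they know, and messages travel along the arcs in both directions.

The step gives each arc one of three outcomes. A \emph{settled} arc is final. An \emph{extended} arc is prolonged by two further arcs. A \emph{dropped} arc is given up for the time being.

\begin{shaded}
\begin{center}\textbf{\large Procedure $\Match(J,S)$}\end{center}
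\textbf{(SI): Tickets.} A vertex with fewer than $D$ outgoing arcs settles all of them, and they are removed. Every other vertex $v$ assigns its tickets $(v,0),(v,1),\dots$ cyclically to its outgoing arcs, and sends each ticket to the head of its arc.

\smallskip\noindent
\textbf{(SII): Matching at the heads.} Each vertex $u$ forms a bipartite graph. The left side holds its incoming arcs. The right side holds a second copy of those incoming arcs that carry a valid ticket. A left arc $e=(x,u)$ is adjacent to a right arc $e'=(v,u)$ if the ticket of $e'$ accepts $x$.

The vertex $u$ computes a maximal matching. If $e$ is matched to $e'$, then $u$ sends $x$ back along $e'$, and we say that $e$ \emph{arrives} at $v$. Of the unmatched left arcs, $u$ settles $b^{14}$ (or all, if there are fewer) and drops the rest.

\smallskip\noindent
\textbf{(SIII): Matching at the tails.} Each vertex $v$ forms a bipartite graph between the arcs that arrived at it and its outgoing arcs. An arrival $e=(x,u)$ is adjacent to $e''=(v,u')$ if some $S_\ell$ contains both $x$ and $u'$.

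The vertex $v$ computes a maximal matching. Matched arrivals are extended, and unmatched arrivals are dropped. All outcomes are reported back.
\end{shaded}

\begin{lemma}\label{lem:match}
Procedure $\Match$ takes $O(1)$ rounds on $J$ and satisfies:
\begin{description}
\item[(M1)] Each vertex settles at most $2D$ arcs. If $|S|<D$, all arcs are settled.
\item[(M2)] At most $4|J|/b$ arcs are dropped.
\item[(M3)] Each extended arc $e=(x,u)$ is assigned arcs $e'=(v,u)$ and $e''=(v,u')$, and an index $\ell$ with $x,u'\in S_\ell$. The maps $e\mapsto e'$ and $e\mapsto e''$ are injective.
\end{description}
\end{lemma}
\begin{proof}
A vertex settles fewer than $D$ arcs in (SI) and at most $b^{14}$ in (SII). If $|S|<D$, then every out-degree is below $D$. This gives (M1). Property (M3) holds because both steps use matchings.

We turn to (M2). Let $v$ be a vertex that hands out tickets, and let $d(v)\ge D$ be its out-degree. Each ticket of $v$ is used at most $\lceil d(v)/D\rceil\le2d(v)/D$ times. By (T1), at most $2d(v)/b$ outgoing arcs of $v$ carry an invalid ticket. So there are at most $2|J|/b$ such arcs in total.

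\emph{Arcs dropped in (SII).} Let $u$ have $\iota(u)$ incoming arcs with invalid tickets. As $J$ has no parallel arcs, the left arcs at $u$ have distinct tails, and the right arcs have distinct tickets. By maximality, no unmatched left arc is adjacent to an unmatched right arc. By (T3), one of the sides has fewer than $b^{14}$ unmatched arcs. The left side is larger than the right side by exactly $\iota(u)$. So in both cases, fewer than $b^{14}+\iota(u)$ left arcs are unmatched, and $u$ drops at most $\iota(u)$ of them. Summing over $u$ gives at most $2|J|/b$.

\emph{Arcs dropped in (SIII).} Distinct arrivals at $v$ use distinct outgoing arcs of $v$. So there are at most $d(v)$ arrivals, and the unmatched arrivals are no more numerous than the unmatched outgoing arcs. By (T2), the number of arrivals with a given tail $x$ is at most
\[
\frac{D}{b^5}\cdot\frac{2d(v)}{D}=\frac{2d(v)}{b^5}.
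\]
If fewer than $b^4$ outgoing arcs are unmatched, then $v$ drops fewer than $b^4\le2d(v)/b$ arcs. Otherwise, the unmatched outgoing arcs have at least $b^4$ distinct heads. By maximality and (F3), the unmatched arrivals then have fewer than $b^4$ distinct tails. So there are at most $2d(v)/b$ of them. Summing over $v$ again gives at most $2|J|/b$.
\end{proof}

Repeating this step $L$ times gives the main tool.

\begin{lemma}[Bundling]\label{lem:bundle}
Let $\cP$ be an installed family of at most $m$ links, with dilation and congestion at most $\lambda$. Suppose that each link has a \emph{class}, an $O(\log n)$-bit string known to both its ends, and that each vertex is an end of links from at most $b$ classes. In $O(L\cdot(3^L\lambda)^2)$ rounds one can drop at most $4L|\cP|/b$ of the links, and install a link $Q(P)$ for each remaining $P\in\cP$, such that:
\begin{description}
\item[(B1)] $Q(P)$ begins with $P$, and its head is the head of some link in the class of $P$.
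\item[(B2)] The links $Q(P)$ have dilation and congestion at most $3^L\lambda$.
\item[(B3)] The links $Q(P)$ have at most $4LT^L\log n\cdot b^{16}n$ distinct (tail, head) pairs.
\end{description}
\end{lemma}
\begin{proof}
Procedure $\Bundle$ runs in steps $i=0,\dots,L-1$. At the start of step $i$, each link $P$ that has been neither settled nor dropped has a \emph{current link} and a \emph{type} $(\theta,\ell_1,\dots,\ell_i)$, where $\theta$ is the class of $P$. The type determines a set of IDs through Lemma \ref{lem:split}:
\[
S^0=[U],\qquad S^{i}=(S^{i-1})_{\ell_i}.
\]
By (F1), $|S^i|\le b^{L-i}$. We maintain three invariants:
\begin{enumerate}
\item The current link of $P$ satisfies (B1).
\item Both its ends lie in the set $S^i$ of its type, and know the type.
\item The current links have dilation and congestion at most $3^i\lambda$.
\end{enumerate}
They hold for $i=0$, when the current link of $P$ is $P$ itself.

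\paragraph{Step $i$.}
Parallel links are handled by grouping them. Suppose that $\mu$ current links have the same type, tail and head. The tail splits them into \emph{batches} whose sizes are the distinct powers of two in the binary expansion of $\mu$. It numbers the links within each batch, and tells the head.

For each type and each size $2^h$, the batches of that type and size are the arcs of a directed graph $J$ without parallel arcs. We run $\Match(J,S^i)$ on all these graphs at once. Each batch communicates over its own links.

If a batch is dropped, so are its links. If it is settled, its current links become the outputs $Q(P)$. Now let a batch $e$ be extended by $e'$, $e''$ and $\ell$. For each $s$, let $Q,Q',Q''$ be the links numbered $s$ in $e,e',e''$; the three batches have the same size. We replace $Q$ by
\[
Q\,\rev{Q'}\,Q'',
\]
and append $\ell$ to its type.

The new link begins with $Q$ and has the head of $Q''$, which belongs to the same class. This preserves the first invariant. The second follows from (M3). Again by (M3), each current link is used at most once in each of the three positions, which preserves the third.

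In step $L-1$ we have $|S^{L-1}|\le b<D$, so all remaining links are settled by (M1).

\paragraph{The bounds.}
All arcs of one graph $J$ stand for the same number of links. By (M2), each step therefore drops at most a $4/b$ fraction of the current links, and at most $4L|\cP|/b$ links are dropped in all.

Property (B1) is the first invariant. Property (B2) follows from the third, as $\sum_{i<L}3^i\le3^L$.

For (B3), fix a step $i$ and a vertex $z$. If $z$ is an end of a current link, then it is an end of a link of $\cP$ in the same class, and it lies in all the sets $S^0\supseteq\dots\supseteq S^i$ of that link's type. By (F2), $z$ occurs in at most $bT^i$ types. There are at most $2\log n$ batch sizes. In each of the resulting graphs $J$, the vertex $z$ settles at most $2D$ batches, and a batch has a single (tail, head) pair. The number of pairs is thus at most
\[
L\cdot n\cdot bT^L\cdot2\log n\cdot2D=4LT^L\log n\cdot b^{16}n .
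\]

A type has $O(\log n)+2L\log b=O(\log n)$ bits. So each step consists of $O(1)$ applications of Observation \ref{obs:sim}, which gives the running time.
\end{proof}

\subsection{The Sparsifier in $2^{O(k^2)}$ Rounds}\label{sec:alg}

Orient each edge $e=(x,y)$ from the smaller ID to the larger, and call $y$ its \emph{target}. The algorithm tries to \emph{route} $e$, by finding vertices $x=x_0,x_1,x_2,\dots$ such that $x_j$ agrees with $y$ on the first $j$ digits. It makes $4L$ passes. Each pass works on the edges that have not been routed yet, and starts each of them afresh. Initially $F$ is empty.

\begin{shaded}
\begin{center}\textbf{\large One Pass of Algorithm $\Sparsify$}\end{center}
Every unrouted edge $e=(x,y)$ becomes \emph{live}, with $x_0=x$ and $P_0(e)=e$.

\smallskip\noindent
For levels $j=0,\dots,L-1$, each live edge $e$ has a link $P_j(e)$ from $x_j$ to its target $y$. Do the following:

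\smallskip\noindent
\textbf{(SI): Bundling.} Let the class of $P_j(e)$ be the first $j+1$ digits of $y$. Apply $\Bundle$ to the links $P_j(e)$ of all live edges. If $P_j(e)$ is dropped, then $e$ stops being live and waits for the next pass.

\smallskip\noindent
\textbf{(SII): Adding a hop.} Otherwise write $Q(P_j(e))=P_j(e)\,R$, and let $x_{j+1}$ be the head of this link. Add to $F$ a new edge $(x_j,x_{j+1})$, called a \emph{hop} of $e$, and embed it along $Q(P_j(e))$.

\smallskip\noindent
\textbf{(SIII): Moving on.} If $x_{j+1}=y$, then $e$ is routed and stops being live. Otherwise set $P_{j+1}(e)=\rev{R}$.
\end{shaded}

A link is named by its edge $e$ and the numbers of the pass, level and step in which it was created. The status of $e$ is reported to $y$ along $P_j(e)$, and from there to $x$. Hops of edges that are later dropped stay in $F$, and so do hops that are loops. Neither does any harm.

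\subsection{Analysis of $\Sparsify$}\label{sec:analysis}

\begin{lemma}\label{lem:inv}
At level $j$, the vertex $x_j$ agrees with $y$ on the first $j$ digits for every live edge, and the links $P_j(e)$ satisfy the assumptions of Lemma \ref{lem:bundle} with $\lambda=3^{jL}$.
\end{lemma}
\begin{proof}
We use induction on $j$. Suppose that the digits agree at level $j$, as they trivially do for $j=0$. Then the class of a link extends the first $j$ digits of either of its ends by one digit. So a vertex is an end of links from at most $b$ classes.

By (B1), $x_{j+1}$ is the head of a link in the class of $P_j(e)$. It therefore agrees with $y$ on $j+1$ digits. The link $P_{j+1}(e)$ is a reversed segment of $Q(P_j(e))$, so (B2) bounds the dilation and congestion at level $j+1$.
\end{proof}

\paragraph{Stretch Analysis.}
By Lemma \ref{lem:inv}, an edge that is not dropped in a pass is routed in it, since agreeing with $y$ on all $L$ digits means being equal to $y$. By Lemma \ref{lem:bundle} and \eqref{eq:par}, the fraction of edges dropped in a pass is at most $4L^2/b\le b^{-1/2}$. After $4L$ passes, at most $m/b^{2L}\le m/n^2<1$ edges remain. So every edge is routed.

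Map each edge to its hops from the pass in which it was routed. They form a walk of length at most $L$ in $F$ between its endpoints, and different edges have different hops. This embeds $G$ into $F$ with dilation $L$ and congestion $1$.

Conversely, the hops from level $j$ of one pass are embedded in $G$ with dilation and congestion at most $3^{(j+1)L}$. Summing over the levels and the passes, $F$ embeds into $G$ with dilation and congestion at most $4L\cdot2\cdot3^{L^2}=\Phi$.

\paragraph{Size Analysis.}
A \emph{bundle} is the set of all hops with a given tail and a given head. There are $4L^2$ calls to $\Bundle$. By (B3) and \eqref{eq:par}, the number of bundles is at most
\begin{equation}\label{eq:size}
16L^3\,T^L\log n\cdot b^{16}n\le b^{17}n\le n^{1+1/k}.
\end{equation}

\paragraph{Round Complexity.}
Each call to $\Bundle$, together with the rest of its level, takes $O(L\Phi^2)$ rounds. The total is $O(L^3\Phi^2)=2^{O(k^2)}$. The local work consists of computing maximal matchings, the sets $S^i\subseteq[U]$ and the tickets, all in time polynomial in $n$. This completes the proof of Theorem \ref{thm:sparsifier}.\qed

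\medskip
The two embeddings transfer any flow from either graph to the other, so they also bound the ratio of the cut values. For the Laplacians, apply the Cauchy--Schwarz inequality along each embedding walk. For every $z\in\mathbb{R}^V$, this gives
\[
\frac1L\sum_{(u,v)\in G}(z_u-z_v)^2\ \le\ \sum_{(u,v)\in F}(z_u-z_v)^2\ \le\ \Phi^2\sum_{(u,v)\in G}(z_u-z_v)^2 .
\]

\paragraph{From the sparsifier to spanners.}
Theorem \ref{thm:spanner} is the case $f=0$ of Theorem \ref{thm:ft}, so we prove them together.

\begin{proof}[Proof of Theorems \ref{thm:spanner} and \ref{thm:ft}]
First let $G$ be unweighted, and run $\Sparsify$. Call a bundle \emph{thin} if it has at most $f\Phi$ hops, and \emph{thick} otherwise. The tail of a bundle knows all its hops. The spanner $H$ is formed as follows.
\begin{itemize}
\item For each thick bundle, the tail picks $f\Phi+1$ hops, and the edges of their walks are added to $H$.
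\item For each hop in a thin bundle, the edge $e$ of $G$ that owns the hop is added to $H$.
\end{itemize}
One message along each walk suffices for both, because the walk of a hop of $e$ passes through the target of $e$. This takes $O(\Phi^2)$ more rounds. A bundle contributes at most $(f+1)\Phi^2$ edges. By \eqref{eq:par} and \eqref{eq:size}, $|E(H)|\le(f+1)b^{19}n$.

Let $E_0$ be a set of at most $f$ edges, and consider an edge $e=(x,y)$ that is in neither $E_0$ nor $H$. All hops of $e$ lie in thick bundles. Each edge of $E_0$ lies on the walks of at most $\Phi$ hops. So in every thick bundle, one of the $f\Phi+1$ chosen walks avoids $E_0$. Replacing each hop on the route of $e$ by such a walk shows that
\[
\dist(x,y,H\setminus E_0)\le L\Phi .
\]

Now let the weights be integers in $[1,n^c]$. Split the edges by weight into the ranges $[2^i,2^{i+1})$. By \eqref{eq:par}, there are at most $c\log n+1\le b$ ranges. They define edge-disjoint subgraphs, so the unweighted algorithm runs on all of them at the same time. The walk that replaces an edge stays within that edge's range. The union of the outputs is therefore an $f$-fault-tolerant spanner with stretch $2L\Phi=2^{O(k^2)}$. It has at most $(f+1)b^{20}n\le(f+1)n^{1+1/k}$ edges.
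\end{proof}

\end{document}
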